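\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mr}{\mathbb{R}}
\newcommand{\dd}{\mathsf{d}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}

\title[The exact range of mixed-norm solvability]{Parabolic equations with measurable coefficients in Sobolev spaces with mixed norms: the exact range of solvability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all pairs $(p,q)$ for which divergence form parabolic equations with measurable coefficients of a given ellipticity are $L_{p,q}$-solvable. For symmetric coefficients with eigenvalues in $[\delta,\delta^{-1}]$, in any dimension $d\ge2$, the necessary and sufficient condition is
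$$
\max\Big\{p^*-1,\ \sqrt{q^*-1},\ \sqrt{(p-1)(q-1)},\ \sqrt{(p'-1)(q'-1)}\Big\}<\frac{1+\delta}{1-\delta}.
$$
Here $p$ is the exponent in space, $q$ is the exponent in time, and $p^*=\max\{p,p'\}$. The Dirichlet and conormal derivative problems are both covered, and unbounded lower-order coefficients are allowed. The main step is the construction of a convex functional whose gradient serves as an optimal test function.
\end{abstract}

\maketitle

\section{Introduction}

A basic question about the parabolic equation
\begin{equation}\label{eq:main}
u_t-D_i\big(a^{ij}(t,x)D_ju\big)=D_ig_i+f
\end{equation}
is whether data $g_i,f\in L_{p,q}$ give rise to a unique solution with $u,Du\in L_{p,q}$. Here $L_{p,q}$ denotes $L_q$ in time with values in $L_p$ in space. The answer is affirmative for all $p,q\in(1,\infty)$ when the coefficients have small mean oscillations in $x$, and under various partial versions of this hypothesis. See, for example, \cite{Kr07,DK11,DK18}. Kim, Ryu, and Woo \cite{KRW} take the $L_{p,q}$-solvability of \eqref{eq:main} as an assumption and deduce from it the solvability of equations with unbounded lower-order coefficients. This leaves the question of when the assumption itself is true. In this paper we answer it for coefficients which are only measurable and uniformly elliptic.

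Some restriction on the exponents is needed for such coefficients. Krylov \cite{Kr16} showed that $L_p$-solvability can fail in one space dimension when $p\notin[3/2,3]$; see Dong and Li \cite{DL} for recent work on this case. For each $q\ne2$, Bechtel, Mooney, and Veraar \cite{BMV} constructed complex coefficients for which the $L_{2,q}$-estimate fails. In the positive direction, the theorem of Meyers \cite{Me} and its parabolic counterparts \cite{GS,DER} give estimates for exponents close to $2$. They do not identify the range.

More is known for elliptic equations. Suppose that the matrix $(a^{ij})$ is symmetric with eigenvalues in $[\delta,\delta^{-1}]$, and put $k=(1-\delta)/(1+\delta)$. In the plane the exact range is $1+k<p<1+1/k$. This rests on Astala's area distortion theorem; see \cite{As,LN,AFS}. The closely related conjecture of Iwaniec on the norm of the Beurling--Ahlfors transform was recently proved in \cite{Iw26}. As its authors point out, the proof extends to the transform on differential forms, which is the operator governing the elliptic problem in higher dimensions.

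We show that, for $d\ge2$, the equation \eqref{eq:main} is $L_{p,q}$-solvable for all such coefficients if and only if
\begin{equation}\label{eq:hex}
k<p-1<\frac1k,\qquad k^2<q-1<\frac1{k^2},\qquad k^2<(p-1)(q-1)<\frac1{k^2}.
\end{equation}
The first condition is the elliptic one. The second says that time alone tolerates a much larger exponent than space. The third couples the two variables and is the central point of the paper. It bounds the region of solvability in the $(1/p,1/q)$-plane by two arcs of hyperbolas. Therefore the region cannot be recovered by interpolation from finitely many pairs of exponents, or from the lines $p=q$ and $p=2$. We have not found this region in the literature, even as a conjecture.

Our proof is an energy estimate. For $2<p<q$ we construct convex functionals $\mathcal W$ on $L_2(\mr^d)$ whose gradients $\Pi=\mathcal W'(u)$ satisfy
$$
\int Du\cdot D\Pi\,dx\ge\frac{2k_1}{1+k_1^2}\int|Du|\,|D\Pi|\,dx,
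$$
where $k_1$ is arbitrarily close to $((p-1)(q-1))^{-1/2}$. The left-hand side controls $\|Du\|_{L_p}^q$. When the equation is tested with $\Pi$, the term with $u_t$ is an exact derivative. To define $\mathcal W$ we project a whole curve of functions onto a convex set which is, in effect, the unit ball of a weak Lebesgue norm of the gradient. The remaining exponents are reached by duality, interpolation, and a real variable lemma of Shen \cite{Sh}.

Several earlier ideas enter this construction. Testing with truncations of the solution goes back to Lewis \cite{Le}. Lemma \ref{lem:two} is in the spirit of the work of Brezis and Stampacchia \cite{BS} on gradient constraints. Ouyang, Spector, and Stockdale \cite{OSS} obtained dimension-free estimates from an obstacle problem and the vanishing of derivatives on its contact set. The form of our functional was suggested by a martingale model of the equation, along the lines of Burkholder \cite{Bu}. The counterexamples are a space-time variant of the staircase laminates of Faraco \cite{Fa}; see also \cite{AFS}. The results of \cite{As,Iw26} are not used.

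Section \ref{sec:main} contains the assumptions and the statements of the results. The estimate for $2<p<q$ is proved in Section \ref{sec:key}. From it we derive the solvability in Section \ref{sec:suff}, and in Section \ref{sec:nec} we prove that \eqref{eq:hex} is necessary. The Appendix gives the proof of a lemma on convex functions of the gradient.

\section{Assumptions and main results}\label{sec:main}

All functions are real-valued or $\mr^d$-valued unless stated otherwise. For an open set $\Omega\subset\mr^d$ and $T\in(0,\infty)$, write $\Omega_T=(0,T)\times\Omega$ and
$$
\|v\|_{L_{p,q}(\Omega_T)}=\Big(\int_0^T\|v(t,\cdot)\|_{L_p(\Omega)}^q\,dt\Big)^{1/q}.
$$
We put $W^{1,0}_{p,q}(\Omega_T)=L_q(0,T;W^1_p(\Omega))$ and $\mathring W^{1,0}_{p,q}(\Omega_T)=L_q(0,T;\mathring W^1_p(\Omega))$. The norms of $L_p(\mr^d)$ and $L_{p,q}=L_{p,q}(\mr^{d+1})$ are denoted by $\|\cdot\|_p$ and $\|\cdot\|_{p,q}$, and $H^1=W^1_2(\mr^d)$. Primes on exponents denote H\"older conjugates. For a vector $\xi\ne0$ we write $\hat\xi=\xi/|\xi|$.

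\subsection{Assumption on the domain}

\begin{assumption}[$\Omega$]\label{as:dom}
The domain $\Omega$ is $\mr^d$, the half space $\mr^d_+$, or a bounded $C^1$ domain.
\end{assumption}

\subsection{Assumption on the coefficients}

For $\delta\in(0,1)$ we set
$$
a_0=\frac{\delta^{-1}+\delta}2,\qquad\varrho=\frac{\delta^{-1}-\delta}2,\qquad k=\frac{1-\delta}{1+\delta},\qquad\text{so that}\quad\frac\varrho{a_0}=\frac{2k}{1+k^2}.
$$

\begin{assumption}[$\delta$]\label{as:coef}
The matrix $A=(a^{ij})$ is a measurable function of $(t,x)\in\mr^{d+1}$, and
$$
|A(t,x)\xi-a_0\xi|\le\varrho|\xi|\quad\text{for all }t,x,\text{ and }\xi\in\mr^d.
$$
\end{assumption}

For symmetric $A$ this means exactly that the eigenvalues lie in $[\delta,\delta^{-1}]$. Any bounded uniformly elliptic matrix, symmetric or not, satisfies the assumption with some $\delta$. The assumption is preserved by transposition, and \eqref{eq:hex} is preserved by passing to $(p',q')$, because $p'-1=1/(p-1)$.

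\subsection{The Dirichlet and conormal derivative problems}

A solution of the conormal derivative problem for \eqref{eq:main} with zero initial condition is a function $u\in W^{1,0}_{p,q}(\Omega_T)$ such that
\begin{equation}\label{eq:weak}
\int_{\Omega_T}\big(-u\varphi_t+(ADu+g)\cdot D\varphi\big)\,dx\,dt=\int_{\Omega_T}f\varphi\,dx\,dt
\end{equation}
for all $\varphi\in C_0^\infty([0,T)\times\overline\Omega)$. For the Dirichlet problem we require $u\in\mathring W^{1,0}_{p,q}(\Omega_T)$ and take $\varphi\in C_0^\infty([0,T)\times\Omega)$.

\begin{theorem}\label{thm:suff}
Let $d\ge1$, let Assumptions \ref{as:dom} $(\Omega)$ and \ref{as:coef} $(\delta)$ hold, and let $p,q\in(1,\infty)$ satisfy \eqref{eq:hex}. Then, for any $g\in L_{p,q}(\Omega_T)^d$ and $f\in L_{p,q}(\Omega_T)$, each of the two problems has a unique solution, and
\begin{equation}\label{eq:est}
\|u\|_{L_{p,q}(\Omega_T)}+\|Du\|_{L_{p,q}(\Omega_T)}\le N\big(\|g\|_{L_{p,q}(\Omega_T)}+\|f\|_{L_{p,q}(\Omega_T)}\big),
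\end{equation}
where $N=N(d,\delta,p,q,\Omega,T)$.
\end{theorem}

By the equation, these solutions lie in the spaces $\mathring{\mathcal H}^1_{p,q}$ and $\mathcal H^1_{p,q}$ of \cite{KRW}. Thus Theorem \ref{thm:suff} verifies Assumptions 2.6 and 2.12 of that paper. Its assumption on the domain holds by \cite[Theorems 5.2 and 5.5]{KRW}. Hence \cite[Theorems 2.9 and 2.13]{KRW} give the following.

\begin{corollary}
Under the hypotheses of Theorem \ref{thm:suff}, let $g\in L_{p,q}(\Omega_T)^d$, and let $a^i,b^i,c$, and $f\in L_{p_1,q_1}(\Omega_T)$ satisfy the summability conditions of \cite[Sections 2.2 and 2.3]{KRW}. Then the Dirichlet and conormal derivative problems with zero initial condition for
$$
u_t-D_i(a^{ij}D_ju+a^iu)+b^iD_iu+cu=D_ig_i+f
$$
are uniquely solvable in the sense of \cite{KRW}. The estimate \eqref{eq:est} holds with the $L_{p_1,q_1}$-norm of $f$, and $N$ now also depends on $a^i,b^i,c$ and on the additional exponents.
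\end{corollary}

For instance, one can take $b^i\in L_{p_2,q_2}$ of any size, where $d/p_2+2/q_2\le1$, $p_2\ge p'$, and $q'<q_2<\infty$.

\subsection{Necessity of the condition}

\begin{theorem}\label{thm:nec}
Let $d\ge2$ and $\delta\in(0,1)$, and let $\Omega$ be a nonempty open set. If $p,q\in(1,\infty)$ do not satisfy \eqref{eq:hex}, then there is a symmetric matrix $A$ satisfying Assumption \ref{as:coef} $(\delta)$ with the following property. There exist $u_n\in C_0^\infty(\Omega_T)$ and bounded vector fields $g_n$ with compact support in $\Omega_T$ such that
$$
\partial_tu_n-\dv(ADu_n)=\dv g_n,\qquad\|Du_n\|_{L_{p,q}(\Omega_T)}=1,\qquad\|g_n\|_{L_{p,q}(\Omega_T)}\to0.
$$
The same holds for $d=1$ if in addition $2\le p\le q$ or $q\le p\le2$.
\end{theorem}

By the closed graph theorem, unique solvability fails for this $A$ under either boundary condition.

\begin{remark}
In the variables $\log(p-1)$ and $\log(q-1)$, measured in units of $\log(1/k)$, the region \eqref{eq:hex} is the open hexagon with vertices $\pm(1,1)$, $\pm(0,2)$, and $\pm(-1,2)$. For $d=1$ we do not claim that it is optimal outside the two sectors in Theorem \ref{thm:nec}. We also make no claim about systems, since Lemma \ref{lem:two} uses the fact that the unknown is scalar.
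\end{remark}

\section{The estimate for $2<p<q$}\label{sec:key}

We first remove the coefficients from the problem. For $E,F\in\mr^d$, let
$$
\dd(E,F)=\big(|F-a_0E|-\varrho|E|\big)_+.
$$
This Lipschitz function is the distance from $F$ to the ball with center $a_0E$ and radius $\varrho|E|$. Under Assumption \ref{as:coef} we have $\dd(E,F)\le|F-AE|$.

\begin{definition}
A pair $(p,q)\in(1,\infty)^2$ is \emph{admissible} (for $\delta$) if there is a constant $N$ such that
\begin{equation}\label{eq:adm}
\|Du\|_{p,q}\le N\|\dd(Du,F)\|_{p,q}
\end{equation}
whenever $u\in C_0^\infty(\mr^{d+1})$, $F\in C_0^\infty(\mr^{d+1})^d$, and $u_t=\dv F$.
\end{definition}

\begin{proposition}\label{prop:key}
If $2<p<q<\infty$ and $k^2(p-1)(q-1)<1$, then $(p,q)$ is admissible, with $N=N(\delta,p,q)$.
\end{proposition}

We shall use the following lemma, which is proved in the Appendix. For a function $\Psi$ on $\mr^d$, we write $\Psi'$ and $\Psi''$ for its gradient and Hessian.

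\begin{lemma}\label{lem:two}
Let $\Psi\in C^\infty(\mr^d)$ be convex, with $\Psi(0)=0$, $\Psi'(0)=0$, and $\Psi''$ bounded. Suppose that $V,R\in H^1$ and $R=-\dv\Psi'(DV)$. Then
\begin{enumerate}[\upshape(i)]
\item $DR=0$ almost everywhere on the set $\{\Psi'(DV)=0\}$;
\item $\displaystyle\int_{\{|DV|>a\}}\frac{DV}{|DV|}\cdot DR\,dx\ge0$ for every $a>0$.
\end{enumerate}
\end{lemma}

\subsection{Construction of the test function}

Let $p,q$ be as in Proposition \ref{prop:key}, and set
$$
\alpha=\frac{p-1}{p-2},\qquad r=\frac{p(q-2)}{q-p}.
$$
Then
\begin{equation}\label{eq:exps}
p(\alpha-1)=2\alpha-1=\frac p{p-2},\qquad r-p=\frac{p(p-2)}{q-p},\qquad r-2=\frac{q(p-2)}{q-p}.
\end{equation}
For $\theta>1$, write $[\beta]=(1-\theta^{-\beta})/(1-\theta^{-1})$ and
\begin{equation}\label{eq:kappa}
\kappa=[\alpha]\Big(1-\frac{\theta^{\alpha-1}-1}{1-\theta^{1-2\alpha}}\cdot\frac{\theta[r]}{[r]-1}\Big).
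\end{equation}
As $\theta\downarrow1$, we have $[\beta]\to\beta$, and therefore
$$
\kappa\to\alpha\Big(1-\frac{r}{p(r-1)}\Big)=\frac{(p-1)(q-1)}{(p-1)(q-1)-1}>\frac1{1-k^2}.
$$
We fix $\theta$ so close to $1$ that
\begin{equation}\label{eq:k1}
\kappa=\frac1{1-k_1^2}\quad\text{for some }k_1\in(k,1).
\end{equation}
We also fix a smooth convex function $\chi$ with $\chi=0$ on $(-\infty,1]$ and $\chi'=1$ on $[\theta,\infty)$. Thus
$$
0\le\chi'\le1,\qquad s-\theta\le\chi(s)\le(s-1)_+,\qquad\chi(\theta)>0.
$$
In the rest of this section the constants $N$ depend only on $\delta$, $p$, and $q$.

Let $M\ge1$, and let $L$ be a positive integer, which will tend to infinity. Put
$$
\mu_j=\theta^{j-L}\quad(j\ge0),\qquad h_j=\mu_j-\mu_{j-1},\qquad\Sigma=\{\theta^i:\ i\in\mathbb Z,\ -L\le i\le L_1\}.
$$
Choose the integers $L_1$ and $n$ so large that
\begin{equation}\label{eq:trunc}
\max\Sigma\ge M\mu_0^{1-\alpha},\qquad\min\Sigma\ge M\mu_n^{1-\alpha}.
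\end{equation}
Each integer power of $\theta$ then belongs to $\Sigma$ for all large $L$. For $V=(V_1,\dots,V_n)\in(H^1)^n$ and $\sigma>0$, define
$$
I_\sigma(V)=\sum_{j=1}^n\mu_j^{2\alpha-1}\int_{\mr^d}\chi\Big(\frac{|DV_j|}{\sigma\mu_j^\alpha}\Big)\,dx.
$$
This is a convex $C^1$ functional on $(H^1)^n$. Let $\mathcal C_0$ be the set of all $V\in(H^1)^n$ with
\begin{equation}\label{eq:constr}
I_\sigma(V)\le\sigma^{-r}\quad\text{for all }\sigma\in\Sigma,
\end{equation}
and let $\mathcal C$ be its closure in $L_2(\mr^d)^n$. By Jensen's inequality, mollifications of elements of $\mathcal C$ lie in $\mathcal C_0$. Hence $\mathcal C\cap(H^1)^n=\mathcal C_0$. With $V_0=0$ and $v_j=(V_j-V_{j-1})/h_j$, we define
\begin{equation}\label{eq:W}
\mathcal W(u)=\frac{\mu_0}2\|u\|_2^2+\min_{V\in\mathcal C}\frac12\sum_{j=1}^nh_j\|u-v_j\|_2^2,\qquad u\in L_2(\mr^d).
\end{equation}
The second term is half the squared distance from $(u,\dots,u)$ to a closed convex subset of a Hilbert space. So the minimizer $V$ is unique, $\mathcal W$ is convex and of class $C^1$ on $L_2(\mr^d)$, and its gradient is
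\begin{equation}\label{eq:Pi}
\Pi=\mathcal W'(u)=\mu_0u+\sum_{j=1}^nh_j(u-v_j)=\mu_nu-V_n.
\end{equation}

From now on let $u\in H^1$ with $|Du|\le M$, and let $V$ be the minimizer in \eqref{eq:W}. The projection onto our convex set is nonexpansive and commutes with translations in $x$. Taking difference quotients, we see that $V\in(H^1)^n$. Thus $V$ solves a differentiable convex minimization problem in $(H^1)^n$ under the finitely many constraints \eqref{eq:constr}, all of which are strict at $0$. By the Kuhn--Tucker theorem there are numbers $\tau_\sigma\ge0$, with $\tau_\sigma=0$ whenever $I_\sigma(V)<\sigma^{-r}$, such that for $1\le j\le n$
\begin{equation}\label{eq:EL}
R_j:=v_{j+1}-v_j=-\dv\Psi_j'(DV_j),\qquad\Psi_j(\xi)=\mu_j^{2\alpha-1}\sum_{\sigma\in\Sigma}\tau_\sigma\chi\Big(\frac{|\xi|}{\sigma\mu_j^\alpha}\Big).
\end{equation}
Here we have set $v_j=u$ for $j>n$. Accordingly, $V_j=\mu_ju-\Pi$ and $R_j=0$ for $j>n$. Lemma \ref{lem:two} applies to each of the equations \eqref{eq:EL}.

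We write
$$
E=Du,\qquad G=D\Pi,\qquad X_j=DV_j.
$$
For fixed $x$, let $X(\mu)$, $\mu\ge\mu_0$, be the piecewise affine curve with $X(\mu_j)=X_j$. It starts at $0$, its derivative jumps by $DR_j$ at $\mu_j$, and it equals $\mu E-G$ for $\mu\ge\mu_n$.

\begin{lemma}\label{lem:max}
We have $|X_j|\le M\mu_j$ almost everywhere, for every $j$.
\end{lemma}

\begin{proof}
Let $y_j=(|X_j|-M\mu_j)_+$, which is integrable. For $j\ge1$, consider
$$
\frac{y_{j+1}-y_j}{h_{j+1}}-\frac{y_j-y_{j-1}}{h_j}.
$$
This expression is nonnegative where $y_j=0$. Where $y_j>0$ it is at least $\hat X_j\cdot DR_j$, because $y_{j\pm1}\ge\hat X_j\cdot X_{j\pm1}-M\mu_{j\pm1}$. By Lemma \ref{lem:two} (ii), the numbers $h_j^{-1}\int(y_j-y_{j-1})\,dx$ are nondecreasing in $j$. They are nonpositive for $j>n$, since $|E|\le M$. Hence all of them are nonpositive. As $y_0=0$, every $y_j$ vanishes.
\end{proof}

Let $\sigma_*$ be the smallest $\sigma\in\Sigma$ for which equality holds in \eqref{eq:constr}, and let $\sigma_*=\infty$ if there is none. Put
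$$
U_j=\{x:|X_j|>\sigma_*\mu_j^\alpha\},\qquad U=\bigcup_{j\ge1}U_j.
$$
These sets have finite measure. By Lemma \ref{lem:max} and \eqref{eq:trunc},
\begin{equation}\label{eq:inside}
I_{\max\Sigma}(V)=0,\qquad|X_j|\le(\min\Sigma)\mu_j^\alpha\quad\text{for }j\ge n.
\end{equation}
So $U_j$ is a null set for $j\ge n$, and $\theta\sigma_*\in\Sigma$ if $\sigma_*<\infty$. Since $\Psi_j'(\xi)=0$ for $|\xi|\le\sigma_*\mu_j^\alpha$, Lemma \ref{lem:two} (i) gives
\begin{equation}\label{eq:local}
DR_j=0\quad\text{almost everywhere outside }U_j.
\end{equation}
In particular, for almost every $x\notin U$ the curve $X$ is a straight line. Therefore
\begin{equation}\label{eq:outside}
G=\mu_0E\quad\text{almost everywhere outside }U.
\end{equation}

Let $\ell(\mu)$ be the piecewise affine function with $\ell(\mu_j)=\mu_j^\alpha$. Then $\ell(\mu)\ge\mu^\alpha$. On $(\mu_{j-1},\mu_j]$ its slope is $[\alpha]\mu_j^{\alpha-1}$, and $\ell(\mu)\le\mu\mu_j^{\alpha-1}$. Hence
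\begin{equation}\label{eq:ell}
\ell'(\mu-)\ge[\alpha]\frac{\ell(\mu)}\mu,\qquad c_j:=\ell'(\mu_j+)-\ell'(\mu_j-)=[\alpha](\theta^{\alpha-1}-1)\mu_j^{\alpha-1}.
\end{equation}
For $x\in U$ we define the measurable function
$$
m=m(x)=\sup\{\mu:|X(\mu)|>\sigma_*\ell(\mu)\}.
$$
Let $i$ be the largest index with $x\in U_i$. Since $|X|-\sigma_*\ell$ is convex between consecutive nodes, we have $\mu_i<m\le\mu_{i+1}$. By \eqref{eq:local}, the curve is straight beyond $\mu_i$. Thus, almost everywhere in $U$,
\begin{equation}\label{eq:exit}
X(m)=mE-G,\qquad X'(m-)=E,\qquad|X(m)|=\sigma_*\ell(m).
\end{equation}
Finally, we set
$$
J=\int_U\Big(k_1^2m|E|^2+\frac{|G|^2}m\Big)\,dx.
$$

\subsection{Estimates of the test function}

The next lemma is the key step.

\begin{lemma}\label{lem:angle}
We have
\begin{equation}\label{eq:angle}
(1+k_1^2)\int_UE\cdot G\,dx\ge J\ge2k_1\int_U|E|\,|G|\,dx
\end{equation}
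and
\begin{equation}\label{eq:size}
\sigma_*^{2-r}\le NJ,\qquad\|G\|_{L_{p'}(U)}\le NJ^{1/q'}.
\end{equation}
\end{lemma}

\begin{proof}
There is nothing to prove if $\sigma_*=\infty$. Otherwise write $\sigma=\sigma_*$ and $s_j=|X_j|/(\sigma\mu_j^\alpha)$, so that $U_j=\{s_j>1\}$. Put
$$
P=\sum_j\mu_j^{2\alpha-1}|U_j|,\qquad S=\sum_j\mu_j^{2\alpha-1}\int_{U_j}s_j\,dx,\qquad Y=\int_U\frac{|X(m)|^2}m\,dx.
$$

\emph{Step 1.} The constraint \eqref{eq:constr} is an equality at $\sigma$, and it holds at $\theta\sigma$. Also, $\chi(s)-\chi(s/\theta)\le(1-\theta^{-1})s\mathbf 1_{\{s>1\}}$. Hence
$$
(1-\theta^{-r})I_\sigma(V)\le I_\sigma(V)-I_{\theta\sigma}(V)\le(1-\theta^{-1})S.
$$
Together with $S-\theta P\le I_\sigma(V)\le S$, this gives
\begin{equation}\label{eq:SP}
\sigma^{-r}\le S\le\frac{\theta[r]}{[r]-1}P.
\end{equation}
Since $\mu_j<m$ on $U_j$, summing a geometric series and using \eqref{eq:exit}, we get
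\begin{equation}\label{eq:PY}
(1-\theta^{1-2\alpha})P\le\int_Um^{2\alpha-1}\,dx\le\sigma^{-2}Y.
\end{equation}

\emph{Step 2.} Fix $x\in U$ outside a null set, and let $y(\mu)=(|X(\mu)|-\sigma\ell(\mu))_+$. This function is Lipschitz, vanishes near $\mu_0$ and on $[m,\infty)$, and is convex between consecutive nodes. At a node with $x\in U_j$, its derivative jumps by $\hat X_j\cdot DR_j-\sigma c_j$. At any other node $y$ vanishes, so the jump is nonnegative. At $m$ the jump equals $\sigma\ell'(m-)-\hat X(m)\cdot E$. Consequently, the identity $\int\ell\,dy'=\int y\,d\ell'$ yields
\begin{multline*}
\ell(m)\big(\sigma\ell'(m-)-\hat X(m)\cdot E\big)+\sum_{j:\,x\in U_j}\mu_j^\alpha\big(\hat X_j\cdot DR_j-\sigma c_j\big)\\
\le\sum_{j:\,x\in U_j}c_j\big(|X_j|-\sigma\mu_j^\alpha\big).
\end{multline*}
The terms $\sigma c_j\mu_j^\alpha$ cancel. We multiply by $\sigma$ and integrate over $U$. The integrals involving $DR_j$ are nonnegative by Lemma \ref{lem:two} (ii), and we drop them. Using \eqref{eq:ell} and \eqref{eq:exit}, we obtain
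$$
[\alpha]Y-\int_UX(m)\cdot E\,dx\le[\alpha](\theta^{\alpha-1}-1)\sigma^2S.
$$
By \eqref{eq:SP}, \eqref{eq:PY}, and the definition \eqref{eq:kappa} of $\kappa$, it follows that
$$
\int_UX(m)\cdot E\,dx\ge\kappa Y.
$$
Substituting $X(m)=mE-G$, we rewrite this as
$$
(2\kappa-1)\int_UE\cdot G\,dx\ge\int_U\Big((\kappa-1)m|E|^2+\kappa\frac{|G|^2}m\Big)\,dx.
$$
In view of \eqref{eq:k1}, division by $\kappa$ gives the first inequality in \eqref{eq:angle}. The second follows from the arithmetic-geometric mean inequality.

\emph{Step 3.} We have $Y\le NJ$ by \eqref{eq:exit}. So \eqref{eq:SP} and \eqref{eq:PY} imply $\sigma^{2-r}\le NJ$, and then
$$
\int_Um^{p/(p-2)}\,dx\le N\sigma^{-2}J\le NJ^{r/(r-2)}.
$$
By \eqref{eq:exps}, this says that $\|m\|_{L_{p/(p-2)}(U)}\le NJ^{1-2/q}$. H\"older's inequality now gives
$$
\|G\|_{L_{p'}(U)}^2\le\|m\|_{L_{p/(p-2)}(U)}\int_U\frac{|G|^2}m\,dx\le NJ^{2-2/q},
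$$
which completes the proof of \eqref{eq:size}.
\end{proof}

\begin{lemma}\label{lem:lower}
For fixed $u$ and $M$, we have $\|Du\|_p^q\le N\liminf_{L\to\infty}J$.
\end{lemma}

\begin{proof}
Suppose that $\sigma\in\Sigma$ and $\sigma<\sigma_*$, so that $\theta\sigma\le\sigma_*$. Let $i=i(x)$ be the largest index with $|X_i|>\theta\sigma\mu_i^\alpha$, and let $i=0$ if there is none. By \eqref{eq:inside} we have $i<n$, and by \eqref{eq:local} we have $DR_j=0$ for $j>i$. Hence
$$
|E|=\frac{|X_{i+2}-X_{i+1}|}{h_{i+2}}\le N_1\sigma\mu_i^{\alpha-1}.
$$
In particular, $i\ge1$ wherever $|E|>N_1\sigma\mu_0^{\alpha-1}$. Using \eqref{eq:exps} and \eqref{eq:constr}, we find that
\begin{equation}\label{eq:tail}
\int_{\{|E|>N_1\sigma\mu_0^{\alpha-1}\}}|E|^p\,dx\le\frac{N_1^p\sigma^p}{\chi(\theta)}I_\sigma(V)\le N_2\sigma^{p-r}.
\end{equation}

We may assume that $E\not\equiv0$. Let $\sigma$ be the smallest integer power of $\theta$ with $N_2\sigma^{p-r}<\|E\|_p^p$. For large $L$ this $\sigma$ belongs to $\Sigma$, and it violates \eqref{eq:tail} because $\mu_0\to0$. Hence $\sigma_*\le\sigma$ for large $L$. By \eqref{eq:exps}, the minimality of $\sigma$, and \eqref{eq:size},
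$$
\|E\|_p^q=\|E\|_p^{p(r-2)/(r-p)}\le N\sigma^{2-r}\le N\sigma_*^{2-r}\le NJ.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Let $u$ and $F$ be smooth with compact support, with $u_t=\dv F$, and take $M=1+\sup|Du|$. We apply the construction to $u(t,\cdot)$ for each $t$. The functional $\mathcal W$ does not depend on $t$, so
\begin{equation}\label{eq:null}
\int_\mr\int_{\mr^d}F\cdot G\,dx\,dt=-\int_\mr\int_{\mr^d}u_t\Pi\,dx\,dt=-\int_\mr\frac d{dt}\mathcal W(u(t,\cdot))\,dt=0.
\end{equation}
Pointwise, we have
$$
F\cdot G\ge a_0E\cdot G-\varrho|E|\,|G|-\dd(E,F)|G|.
$$
Since $k<k_1<1$, the number
$$
2\varepsilon=\frac{a_0}{1+k_1^2}-\frac\varrho{2k_1}
$$
is positive. By Lemma \ref{lem:angle}, \eqref{eq:outside}, and Young's inequality, for each $t$ we have
\begin{align*}
\int_{\mr^d}F\cdot G\,dx&\ge2\varepsilon J-N\|\dd(Du,F)\|_pJ^{1/q'}-\mu_0\|F\|_2\|Du\|_2\\
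&\ge\varepsilon J-N\|\dd(Du,F)\|_p^q-\mu_0\|F\|_2\|Du\|_2.
\end{align*}
The left-hand side is a continuous function of $t$, and it is bounded below by an integrable function independent of $L$. By Lemma \ref{lem:lower}, its lower limit as $L\to\infty$ is at least $N^{-1}\|Du\|_p^q-N\|\dd(Du,F)\|_p^q$. Fatou's lemma and \eqref{eq:null} now give \eqref{eq:adm}.
\end{proof}

\section{Proof of Theorem \ref{thm:suff}}\label{sec:suff}

Let $\mathcal R=D(\partial_t-a_0\Delta)^{-1}\dv$ be the Fourier multiplier on $\mr^{d+1}$ with symbol $-\xi\otimes\xi/(i\tau+a_0|\xi|^2)$. Its norm on $L_2$ is at most $1/a_0$. By the maximal regularity of the heat equation, it is bounded on $L_{p,q}$ for all $p,q\in(1,\infty)$; see \cite{Kr01}. For $A$ satisfying Assumption \ref{as:coef}, put $B=A-a_0I$. Since $\varrho<a_0$, the operator
$$
\mathcal S_A=\mathcal R(I-B\mathcal R)^{-1}=\sum_{j\ge0}\mathcal R(B\mathcal R)^j
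$$
is bounded on $L_2$. If $u_t=\dv(ADu+g)$ in $\mr^{d+1}$ and $Du,g\in L_2$, then $Du=\mathcal R(BDu+g)$, and so $Du=\mathcal S_Ag$.

\begin{lemma}\label{lem:equiv}
A pair $(p,q)$ is admissible if and only if there is a constant $N$ such that
\begin{equation}\label{eq:SA}
\|\mathcal S_Ag\|_{p,q}\le N\|g\|_{p,q}
\end{equation}
for all $g\in L_2\cap L_{p,q}$ and all $A$ satisfying Assumption \ref{as:coef}. In this case $I-B\mathcal R$ has an inverse on $L_{p,q}$, bounded uniformly in $A$, and $(p',q')$ is also admissible. The admissible pairs form a convex set in the variables $(1/p,1/q)$.
\end{lemma}

\begin{proof}
Let $(p,q)$ be admissible. For $\phi\in C_0^\infty(\mr^{d+1})^d$, put $h=\phi_t-a_0\Delta\phi$, $u=\dv\phi$, and $F=a_0Du+h$. Then $u_t=\dv F$, $Du=\mathcal Rh$, and $\dd(Du,F)\le|h-B\mathcal Rh|$. Thus \eqref{eq:adm} implies
$$
\|h\|_{p,q}\le N\|(I-B\mathcal R)h\|_{p,q}.
$$
Such fields $h$ are dense in $L_{p,q}$. Indeed, an element of $L_{p',q'}$ annihilating them has Fourier transform supported at the origin, so it is a polynomial and hence zero. The estimate therefore holds for all $h\in L_{p,q}$. It also holds with $\lambda B$ in place of $B$ for $0\le\lambda\le1$. By the method of continuity, $I-B\mathcal R$ is invertible both on $L_{p,q}$ and on $L_2\cap L_{p,q}$. This proves \eqref{eq:SA}.

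Conversely, let $u,F$ be as in \eqref{eq:adm}. There is a symmetric $A$ satisfying Assumption \ref{as:coef} such that
\begin{equation}\label{eq:select}
|F-ADu|=\dd(Du,F).
\end{equation}
To see this, write $E=Du$, and let $Z$ be the point of the ball $\{|Z|\le\varrho|E|\}$ nearest to $F-a_0E$. Where $Z=0$, take $A=a_0I$. Elsewhere take $A=a_0I+(|Z|/|E|)O$, where $O$ is the reflection exchanging $\hat E$ and $\hat Z$, or the identity if they coincide. Now \eqref{eq:SA} with $g=F-ADu$ gives \eqref{eq:adm}.

After the reflection $t\to-t$, the adjoint of $\mathcal S_A$ is the operator associated with the transpose of $A(-t,x)$. This proves the assertion about $(p',q')$. The convexity follows from the Riesz--Thorin theorem for mixed norms \cite{BP}.
\end{proof}

We record a localization formula. Let $\zeta\in C_0^\infty(\mr^{d+1})$, and suppose that $u_t=\dv(ADu)$ with $u,Du\in L_2$ in a neighborhood of the support of $\zeta$. Put
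$$
g_0=-uAD\zeta,\qquad f_0=u\zeta_t-ADu\cdot D\zeta,\qquad w(t)=\int_{-\infty}^te^{a_0(t-s)\Delta}f_0(s)\,ds.
$$
Then $v=\zeta u-w$ solves $v_t=\dv(ADv+g_0+BDw)$. By the energy estimates for the heat equation, $Dw\in L_2\cap L_{2,\infty}$. Hence
\begin{equation}\label{eq:cut}
D(\zeta u)=Dw+\mathcal S_A(g_0+BDw).
\end{equation}

We also need the following result. It is the one-dimensional case of \cite[Theorem 3.2]{Sh}, applied on intervals increasing to $\mr$. We write $(\varphi)_I$ for the mean of $\varphi$ over $I$, and $\lambda I$ for the concentric dilate of $I$.

\begin{lemma}[Shen]\label{lem:shen}
Let $1<s<s_0$, and let $\varphi\in L_1(\mr)$ and $\psi\in L_s(\mr)$ be nonnegative. Suppose that for each bounded interval $I$ there are functions $\varphi_1,\varphi_2\ge0$ with $\varphi\le\varphi_1+\varphi_2$ on $2I$ and
$$
(\varphi_1)_{2I}\le N_0(\psi)_{32I},\qquad(\varphi_2^{s_0})_{2I}^{1/s_0}\le N_0(\varphi+\psi)_{32I}.
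$$
Then $\|\varphi\|_{L_s(\mr)}\le N(s,s_0,N_0)\|\psi\|_{L_s(\mr)}$.
\end{lemma}

\begin{proposition}\label{prop:hex}
Every pair satisfying \eqref{eq:hex} is admissible.
\end{proposition}

\begin{proof}
By duality we may assume that $q\ge p$. The pair $(2,2)$ is admissible by Lemma \ref{lem:equiv}.

\emph{Case 1: $p\ge2$.} By Proposition \ref{prop:key}, only the pairs with $2=p<q$ or $2<p=q$ remain. That proposition and duality provide an admissible pair $(\tilde p,\tilde q)$ with $\tilde q<\tilde p<2$. For small $\varepsilon>0$, the pair $(p_0,q_0)$ given by
$$
\Big(\frac1{p_0},\frac1{q_0}\Big)=(1+\varepsilon)\Big(\frac1p,\frac1q\Big)-\varepsilon\Big(\frac1{\tilde p},\frac1{\tilde q}\Big)
$$
satisfies the hypotheses of Proposition \ref{prop:key}. So $(p,q)$ is admissible by convexity.

\emph{Case 2: $p<2$.} Since $p>1+k$, the pair $(p,p)$ is admissible by Case 1 and duality. Let $q>p$, and fix $q_0$ with $\max\{q,2\}<q_0<1+k^{-2}$. The pair $(2,q_0)$ is admissible by Case 1.

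Let $Q_\lambda=(-\lambda^2,\lambda^2)\times B_\lambda$. We claim that if $u_t=\dv(ADu)$ in $Q_4$ and $u,Du\in L_2(Q_4)$, then
\begin{equation}\label{eq:RH}
\|Du\|_{L_{p,q_0}(Q_1)}\le N\|Du\|_{L_{2,q_0}(Q_1)}\le N\|Du\|_{L_p(Q_4)}.
\end{equation}
The first inequality is H\"older's. For the second, we subtract a constant from $u$ so that $\|u\|_{L_p(Q_4)}\le N\|Du\|_{L_p(Q_4)}$. This is possible by the Poincar\'e inequality, since the equation bounds the time derivative of a smooth spatial average of $u$. Moser's local maximum estimate and the Caccioppoli inequality (see \cite[Chapter VI]{Li}) then give
$$
\|u\|_{L_\infty(Q_3)}+\|Du\|_{L_2(Q_2)}\le N\|Du\|_{L_p(Q_4)}.
$$
Use \eqref{eq:cut} with $\zeta\in C_0^\infty(Q_2)$ equal to $1$ on $Q_1$. Both $\|g_0\|_{2,q_0}$ and $\|Dw\|_{2,q_0}$ are bounded by $N\|Du\|_{L_p(Q_4)}$, the latter because $\|Dw\|_{2,q_0}\le N\|f_0\|_{2,2}$. So \eqref{eq:RH} follows from \eqref{eq:SA} for $(2,q_0)$.

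Now let $g\in C_0^\infty(\mr^{d+1})^d$, $\varphi(t)=\|\mathcal S_Ag(t,\cdot)\|_p^p$, and $\psi(t)=\|g(t,\cdot)\|_p^p$. Given an interval $I$, set
$$
g^{(1)}=g\mathbf 1_{32I}(t),\qquad g^{(2)}=g-g^{(1)},\qquad\varphi_i(t)=2^p\|\mathcal S_Ag^{(i)}(t,\cdot)\|_p^p.
$$
By scaling and translation we may assume that $2I=(-1,1)$. The estimate for $(p,p)$ shows that $\varphi\in L_1(\mr)$ and $\int_\mr\varphi_1\,dt\le N\int_{32I}\psi\,dt$. The field $\mathcal S_Ag^{(2)}$ is the gradient of an energy solution, which solves the homogeneous equation in $32I\times\mr^d$. Cover $\mr^d$ by unit balls centered at the points of a lattice, and sum the $p$th powers of the corresponding translates of \eqref{eq:RH}. By the triangle inequality in $L_{q_0/p}$,
$$
\|\varphi_2\|_{L_{q_0/p}(2I)}\le N\int_{32I}\varphi_2\,dt\le N\int_{32I}(\varphi+\psi)\,dt.
$$
Lemma \ref{lem:shen} with $s=q/p$ and $s_0=q_0/p$ yields \eqref{eq:SA} for smooth $g$. The general case follows by density.
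\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:suff}]
In this proof $\|\cdot\|$ denotes the norm of $L_{p,q}(\Omega_T)$.

\emph{The whole space.} Redefine $B$, $g$, and $f$ to be zero for $t\notin(0,T)$, and let $w(t)=\int_0^te^{a_0(t-s)\Delta}f(s)\,ds$. By uniqueness for the heat equation, $u\in W^{1,0}_{p,q}(\Omega_T)$ is a solution if and only if
$$
u(t)=w(t)+\int_0^te^{a_0(t-s)\Delta}\dv h(s)\,ds,\qquad h=BDu+g.
$$
In terms of $h$, this is the equation $(I-B\mathcal R)h=g+BDw$. By Proposition \ref{prop:hex} and Lemma \ref{lem:equiv}, it has a unique solution in $L_{p,q}$. That solution vanishes for $t\notin(0,T)$, because $B$ and $g$ do. The bounds for the heat kernel and its gradient then give
\begin{equation}\label{eq:whole}
T^{-1/2}\|u\|+\|Du\|\le N(d,\delta,p,q)\big(\|g\|+T^{1/2}\|f\|\big).
\end{equation}

\emph{The half space.} Let $O$ be the reflection in $\{x_1=0\}$. For $x_1<0$, put
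$$
A(t,x)=OA(t,Ox)O,\qquad g(t,x)=\mp Og(t,Ox),\qquad f(t,x)=\mp f(t,Ox).
$$
The upper sign is for the Dirichlet problem and the lower sign for the conormal derivative problem. Assumption \ref{as:coef} is preserved. By uniqueness, the solution in the whole space is odd or even in $x_1$, respectively, and its restriction solves the problem in $\mr^d_+$. Conversely, the odd or even extension of a solution in $\mr^d_+$ is a solution in $\mr^d$. This gives existence, uniqueness, and \eqref{eq:whole}.

\emph{Bounded domains.} We first prove \eqref{eq:est} for an arbitrary solution $u$. Choose $\delta_1<\delta$ such that \eqref{eq:hex} still holds for $\delta_1$. Near a boundary point, after a rotation, $\Omega$ coincides with $\{x_1>\gamma(x')\}$, where $\sup|D\gamma|$ is as small as we wish. The map $x\mapsto(x_1-\gamma(x'),x')$ preserves volume. For small $\sup|D\gamma|$ it transforms $A$ into a matrix satisfying Assumption \ref{as:coef} $(\delta_1)$.

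Take a finite smooth partition of unity subordinate to such neighborhoods and to $\Omega$. For each of its members $\zeta(x)$, the function $\zeta u$ is a solution with data $\zeta g-uAD\zeta$ and $\zeta f-(ADu+g)\cdot D\zeta$. Applying \eqref{eq:whole} and summing, we get
$$
T^{-1/2}\|u\|+\|Du\|\le N\big(\|g\|+\|u\|\big)+NT^{1/2}\big(\|f\|+\|g\|+\|Du\|\big),
$$
with $N$ independent of $T$. This proves \eqref{eq:est} for $T\le T_0$, where $T_0=T_0(d,\delta,p,q,\Omega)$. For larger $T$ we advance in steps of length $T_0/2$. At each step we apply the short-time estimate to $\eta(t)u$, where the cut-off $\eta$ rises from $0$ to $1$ within the interval already treated. Thus \eqref{eq:est} holds, and uniqueness follows.

For existence, let $\mathcal X$ be $\mathring W^{1,0}_{p',q'}(\Omega_T)$ or $W^{1,0}_{p',q'}(\Omega_T)$, according to the boundary condition. This space is reflexive, and its dual consists of the functionals $\varphi\mapsto\int_{\Omega_T}(f\varphi-g\cdot D\varphi)\,dx\,dt$ with $f,g\in L_{p,q}(\Omega_T)$. By \eqref{eq:est}, the functionals for which a solution exists form a closed subspace. If $v\in\mathcal X$ annihilates this subspace, then
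$$
\int_{\Omega_T}(u_tv+ADu\cdot Dv)\,dx\,dt=0
$$
whenever $u(T-t,x)$ is a test function in \eqref{eq:weak}. So $v(T-t,x)$ solves the problem with zero data for the transpose of $A(T-t,x)$. By \eqref{eq:est} for $(p',q')$, we have $v=0$. Hence a solution exists for all data.
\end{proof}

\section{Proof of Theorem \ref{thm:nec}}\label{sec:nec}

The examples alternate two operations. A fast oscillation in $t$ changes the flux $F$ and hardly affects $Du$. A fast oscillation in $x$ changes $Du$ and hardly affects $F$.

We identify $\mathbb C$ with the $(x_1,x_2)$-plane in $\mr^d$. When $d=1$, only real numbers are allowed. Let
$$
\mathcal D=\{z\in\mathbb C:|z-a_0|\le\varrho\}=\{z\in\mathbb C:|z-1|\le k|z+1|\}.
$$
This disc is invariant under $z\mapsto1/z$, and $\dd(E,zE)=0$ for $z\in\mathcal D$ and $E\in\mathbb C$. Suppose that $\varepsilon>0$ and $z_+\ne z_-$ satisfy
\begin{equation}\label{eq:z}
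z_+,\ z_-,\ \frac{z_+}{z_-}\in\mathcal D,\qquad\frac{z_\pm}{\rho_\pm}\in[z_-,z_+],\quad\text{where }\rho_\pm=1+\varepsilon(1-z_\mp)\ne0.
\end{equation}
Here $[z_-,z_+]$ is the segment joining the two points.

Define a Markov chain $(E_n,F_n)$ as follows. Start from $E_0=z_+$ and $F_0=1$. If $E_n=z_\pm F_n$, put $F_{n+1}=\rho_\pm F_n$. Then let $E_{n+1}$ be $z_+F_{n+1}$ or $z_-F_{n+1}$, with probabilities chosen so that its conditional mean is $E_n$. This is possible by \eqref{eq:z}.

\begin{lemma}\label{lem:chain}
If $(p,q)$ is admissible, then $\sup_n(1+\varepsilon)^{-np/q}\,\mathbb E|E_n|^p<\infty$.
\end{lemma}

\begin{proof}
Let $Q=(0,1)^d$. We claim that for each $n$ and each $\eta>0$ there exist $\phi\in C_0^\infty((0,1)\times Q)^d$, bounded measurable vector fields $\mathsf E,\mathsf F$ on $(0,1)\times Q$, and a finite union of intervals $T_n\subset(0,1)$ with $|T_n|=(1+\varepsilon)^{-n}$, such that:
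\begin{enumerate}[(a)]
\item $E_0+D\dv\phi-\mathsf E$ and $F_0+\phi_t-\mathsf F$ have norm less than $\eta$ in $L_{p,q}((0,1)\times Q)$;
\item $\dd(\mathsf E,\mathsf F)=0$;
\item for $t\in T_n$, the pair $(\mathsf E,\mathsf F)$ is independent of $t$ and, as a function on $Q$, has the law of $(E_n,F_n)$.
\end{enumerate}
For $n=0$ take $\phi=0$. To pass from $n$ to $n+1$, we make two modifications, each of which adds an arbitrarily small error in (a).

\emph{Oscillation in $t$.} On $T_n\times Q$, put $Z(x)=(\rho_\pm-1)\mathsf F$ where $\mathsf E=z_\pm\mathsf F$. Fix $\tilde Z\in C_0^\infty(Q)^d$ close to $Z$ in $L_p$. Cut $T_n$ into short intervals, and let $T_{n+1}$ consist of the first $1/(1+\varepsilon)$ of each. Define $\psi(t)$ by $\psi(0)=0$ and
$$
\psi'=\mathbf 1_{T_{n+1}}-\varepsilon^{-1}\mathbf 1_{T_n\setminus T_{n+1}}.
$$
Then $\psi(1)=0$, and $\sup|\psi|$ is as small as we please. Add $\psi\tilde Z$ to $\phi$ and $\psi'Z$ to $\mathsf F$. The new errors in (a) are $\psi D\dv\tilde Z$ and $\psi'(\tilde Z-Z)$, and both are small. On $T_n\setminus T_{n+1}$ the new flux equals $(z_\mp/z_\pm)\mathsf E$, so (b) holds there. On $T_{n+1}$ the new pair has the law of $(E_n,F_{n+1})$.

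\emph{Oscillation in $x$.} Let $O\subset Q$ be one of the finitely many sets on which the latter pair takes a constant value $(\bar E,\bar F)$. Write
$$
\bar E=(\lambda z_++(1-\lambda)z_-)\bar F,\qquad\lambda\in[0,1],\qquad e=(z_+-z_-)\bar F.
$$
Let $\omega$ be a $1$-periodic $C^{1,1}$ function with $\omega''=1-\lambda$ on $(0,\lambda)$ and $\omega''=-\lambda$ on $(\lambda,1)$. Fix $\zeta\in C_0^\infty((0,1)\times Q)$ close to the indicator of $T_{n+1}\times O$ in $L_{p,q}$. Add $\nu^{-2}\zeta\,\omega(\nu\hat e\cdot x)e$ to $\phi$, and on $T_{n+1}\times O$ add $\omega''(\nu\hat e\cdot x)e$ to $\mathsf E$. For large $\nu$ the new errors in (a) are small.

The new field $\mathsf E$ takes the values $z_+\bar F$ and $z_-\bar F$ on $O$, in proportions tending to $\lambda$ and $1-\lambda$ as $\nu\to\infty$. By switching between these two values on a set of small measure, we make the proportions exact. After this is done for every $O$, conditions (b) and (c) hold for $n+1$. Finally, the fields added to $\phi$ can be approximated by smooth compactly supported fields, together with their derivatives $\partial_t$ and $D^2$ in $L_{p,q}$. The claim follows.

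Fix $\phi_0\in C_0^\infty(\mr^{d+1})^d$ equal to $tF_0+\frac12|x|^2E_0$ on $(0,1)\times Q$. Take $\eta=1$, $u=\dv(\phi_0+\phi)$, and $F=(\phi_0+\phi)_t$. Then $u_t=\dv F$. By (a) and (b), $\|\dd(Du,F)\|_{p,q}$ is bounded independently of $n$. By (a) and (c),
$$
\|Du\|_{p,q}\ge|T_n|^{1/q}(\mathbb E|E_n|^p)^{1/p}-1.
$$
The lemma now follows from \eqref{eq:adm}.
\end{proof}

\begin{lemma}\label{lem:three}
The pair $(p,q)$ is not admissible in each of the following cases:
\begin{enumerate}[\upshape(i)]
\item $d\ge1$, $k^2(p-1)(q-1)>1$, and $k(q-1)>1$;
\item $d\ge2$ and $k^2(q-1)>1$;
\item $d\ge2$ and $k(p-1)>1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $z_\pm=(1\pm k)/q'$. Then $z_+/z_-=\delta^{-1}$, and $z_-<1<z_+$ because $k(q-1)>1$. For small $\varepsilon$ we have $0<\rho_-<1<\rho_+$, and \eqref{eq:z} holds. Let
$$
\beta=1-\frac1p-\frac1q\in(0,1),\qquad Z_n=F_n^{p-1}(E_n-\beta F_n).
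$$
If $E_n=z_\pm F_n$, then $Z_n=F_n^p(z_\pm-\beta)$, and the conditional mean of $Z_{n+1}$ is $F_n^p\rho_\pm^{p-1}(z_\pm-\beta\rho_\pm)$. For $\gamma\in\mr$, the expression
\begin{equation}\label{eq:gain}
\rho_\pm^{p-1}(z_\pm-\beta\rho_\pm)-(1+\varepsilon)^\gamma(z_\pm-\beta)
\end{equation}
vanishes at $\varepsilon=0$. When $\gamma=p/q$, its derivative at $\varepsilon=0$ equals, for either sign,
$$
p\beta\Big(z_++z_--\frac1{q'}\Big)-(p-1)z_+z_-=\frac{k^2(p-1)(q-1)-1}{qq'}>0.
$$
Hence \eqref{eq:gain} is positive for both signs for some $\gamma>p/q$ and some small $\varepsilon$. It follows that $\mathbb EZ_n\ge(1+\varepsilon)^{\gamma n}Z_0$, where $Z_0=z_+-\beta>0$. Since $Z_n\le z_-^{1-p}E_n^p$, the conclusion of Lemma \ref{lem:chain} fails.

(ii) Take $z_\pm=\gamma(1\pm ik)$ with $\gamma>0$. Then $z_+/z_-\in\partial\mathcal D$, $\rho_-=\overline{\rho_+}$, and
$$
\frac{z_+}{\rho_+}=z_+-\varepsilon\frac{z_+-|z_+|^2}{\rho_+}.
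$$
At $\varepsilon=0$, the real part of the last fraction is $\gamma-\gamma^2(1+k^2)$, which has a simple zero at $\gamma=1/(1+k^2)$. By the implicit function theorem, for small $\varepsilon$ we can choose $\gamma=1/(1+k^2)+O(\varepsilon)$ so that the fraction is purely imaginary. Its imaginary part is then positive, so $z_\pm/\rho_\pm\in[z_-,z_+]$. Moreover, $1/z_\pm$ tends to $1\mp ik$, an interior point of $\mathcal D$. Thus \eqref{eq:z} holds for small $\varepsilon$. For this chain,
$$
|E_n|=|z_+|\,|\rho_+|^n,\qquad|\rho_+|=1+\frac{k^2}{1+k^2}\varepsilon+O(\varepsilon^2).
$$
Since $q>1+k^{-2}$, we have $|\rho_+|>(1+\varepsilon)^{1/q}$ for small $\varepsilon$. Again the conclusion of Lemma \ref{lem:chain} fails.

(iii) We use Meyers' example \cite{Me}. Let $y=(x_1,x_2,0,\dots,0)$ and
$$
A=\delta I+(\delta^{-1}-\delta)\hat y\otimes\hat y,\qquad u=|y|^{\delta-1}x_1.
$$
Then $u\in W^1_{2,\mathrm{loc}}$ is a stationary solution. Its gradient is not in $L_p$ near the origin, because $p>1+1/k=2/(1-\delta)$. In \eqref{eq:cut}, choose $\zeta$ equal to $1$ near the origin and independent of $y$ for small $|y|$. Then $g_0$ and $f_0$ are bounded with compact support. Since $p>2$ and $d\ge2$, the heat kernel bounds give $\|Dw(t,\cdot)\|_p\le N(1+|t|)^{-1}$. If $(p,q)$ were admissible, \eqref{eq:cut} and \eqref{eq:SA} would imply $D(\zeta u)\in L_{p,q}$, which is false.
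\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nec}]
Suppose that $(p,q)$ is admissible for $\delta$. A small change of $\delta$ changes $\dd(E,F)$ by at most a small multiple of $|E|$, which can be absorbed in \eqref{eq:adm}. Hence $(p,q)$ remains admissible when $k$ is slightly increased. By Lemma \ref{lem:equiv}, so does $(p',q')$. We apply Lemma \ref{lem:three} with this larger value of $k$.

If $d\ge2$, parts (iii) and (ii) give the upper bounds for $p-1$ and $q-1$ in \eqref{eq:hex}. Part (i) gives the upper bound for their product, since $k(p-1)\le1$ and $k^2(p-1)(q-1)>1$ together imply $k(q-1)>1$. The lower bounds follow in the same way from $(p',q')$. If $d=1$ and $2\le p\le q$, then \eqref{eq:hex} reduces to $k^2(p-1)(q-1)<1$. This follows from part (i) alone, whose second inequality is then implied by the first. The case $q\le p\le2$ follows by duality.

Thus, under the hypotheses of the theorem, $(p,q)$ is not admissible. So there are smooth compactly supported pairs $(u_n,F_n)$ with $\partial_tu_n=\dv F_n$ and
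$$
\|\dd(Du_n,F_n)\|_{p,q}<n^{-1}\|Du_n\|_{p,q}.
$$
These properties are preserved by parabolic scaling, translation, and multiplication by constants. We may therefore assume that $\|Du_n\|_{p,q}=1$ and that the pairs are supported in disjoint cylinders in $\Omega_T$. On the $n$th cylinder let $A$ be the symmetric matrix from \eqref{eq:select} for $(u_n,F_n)$, and let $A=I$ elsewhere. Then $g_n=F_n-ADu_n$ has the required properties.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:two}]
(i) Suppose that $0\le\Psi''\le\Lambda I$. Then
$$
|\Psi'(\xi)-\Psi'(\eta)|^2\le\Lambda\big(\Psi'(\xi)-\Psi'(\eta)\big)\cdot(\xi-\eta).
$$
Write $\delta_zv=v(\cdot+z)-v$. We apply $\delta_z$ to the equation and test with $\delta_zV$. This gives
$$
\|\delta_z\Psi'(DV)\|_2^2\le\Lambda\int_{\mr^d}\delta_zR\,\delta_zV\,dx\le\Lambda|z|^2\|DR\|_2\|DV\|_2.
$$
Hence $\Psi'(DV)\in(H^1)^d$. The derivatives of a Sobolev function vanish almost everywhere on its zero set. So $R=0$ almost everywhere on $\{\Psi'(DV)=0\}$. Since $R\in H^1$, the same fact shows that $DR=0$ almost everywhere on that set.

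(ii) For $\varepsilon>0$, let $\Psi_\varepsilon(\xi)=\Psi(\xi)+\varepsilon|\xi|^2/2$, and let $w=w_\varepsilon\in H^1$ minimize
$$
\frac12\|w-V-R\|_2^2+\int_{\mr^d}\Psi_\varepsilon(Dw)\,dx.
$$
Then
\begin{equation}\label{eq:visc}
V+R-w=-\dv\Psi_\varepsilon'(Dw).
\end{equation}
This equation is uniformly elliptic, so $w\in W^2_2(\mr^d)$ by the method of difference quotients. Subtract the equation for $V$ and test with $w-V$. By the monotonicity of $\Psi'$,
$$
\|w-V\|_2^2+\varepsilon\int_{\mr^d}Dw\cdot(Dw-DV)\,dx\le0.
$$
Thus $\|Dw\|_2\le\|DV\|_2$, and $w\to V$ in $L_2$ as $\varepsilon\to0$. These two facts imply that $w\to V$ in $H^1$.

Let $\Phi$ be another function with the properties required of $\Psi$. For vector fields $P,Q\in(H^1)^d$, we have $\int\dv P\,\dv Q\,dx=\int\operatorname{tr}(DP\,DQ)\,dx$. Multiplying \eqref{eq:visc} by $-\dv\Phi'(Dw)$, we therefore get
$$
\int_{\mr^d}\Phi'(Dw)\cdot D(V+R-w)\,dx=\int_{\mr^d}\operatorname{tr}\big(\Phi''(Dw)\,D^2w\,\Psi_\varepsilon''(Dw)\,D^2w\big)\,dx\ge0.
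$$
The last inequality holds because $D^2w$ is symmetric and the matrices $\Phi''$ and $\Psi_\varepsilon''$ are nonnegative. Letting $\varepsilon\to0$, we obtain $\int\Phi'(DV)\cdot DR\,dx\ge0$.

Now take $\Phi(\xi)=\varphi_n(|\xi|)$, where $\varphi_n$ is smooth and convex, $\varphi_n=0$ on $[0,a]$, and $\varphi_n'=1$ on $[a+1/n,\infty)$. The set $\{|DV|>a\}$ has finite measure, so (ii) follows by dominated convergence as $n\to\infty$.
\end{proof}

\end{document}
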